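# Independence of $p$ for the reduction mod $p$ of crystalline representations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix two integers $d$ and $m$. We prove that the semisimplified reduction of a $d$-dimensional crystalline representation of $\operatorname{Gal}(\overline{\mathbf Q}_p/\mathbf Q_p)$ with Hodge–Tate weights in $[0,m(p-1))$ is given by a finite table of formulas which does not depend on $p$. There is no hypothesis on the slopes, and no regularity or genericity hypothesis. We deduce that the existence of a crystalline lift of a tame inertial type is also decided by a criterion independent of $p$. Both results extend to unramified base fields. The proof shows that Wach modules have Frobenius matrices with boundedly many terms, and then applies elimination of quantifiers.

## Introduction

Throughout, $p$ is an odd prime and $\operatorname{val}$ is the valuation on $\overline{\mathbf Q}_p$ with $\operatorname{val}(p)=1$. Given nonnegative integers $\mathbf h=(h_1,\dots,h_d)$ and a matrix $A\in \operatorname{GL}_d(\overline{\mathbf Q}_p)$, define a filtered $\varphi$-module $D_{\mathbf h,A}$ with basis $\mathbf e=(e_1,\dots,e_d)$ by
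$$\varphi(\mathbf e)=\mathbf e\cdot A,\qquad \operatorname{Fil}^jD_{\mathbf h,A}=\langle e_i : h_i\geqslant j\rangle .$$
We call $A$ *admissible* if $D_{\mathbf h,A}$ is weakly admissible. In that case [CF] provides a crystalline representation $V_{\mathbf h,A}$ of $\operatorname{Gal}(\overline{\mathbf Q}_p/\mathbf Q_p)$ with $\mathrm D_{\rm cris}(V_{\mathbf h,A}^*)=D_{\mathbf h,A}$. Every crystalline representation with Hodge–Tate weights $\mathbf h$ has this form. We write $\overline V_{\mathbf h,A}$ for its semisimplified reduction. The representation $V_{k,a_p}$ of [Ber12] is the case $\mathbf h=(k-1,0)$ and $A=\left(\begin{smallmatrix}0&-1\\ p^{k-1}&a_p\end{smallmatrix}\right)$.

The possible constituents of $\overline V_{\mathbf h,A}$ are indexed as follows. A word $w=(w_0,\dots,w_{\ell-1})$ with letters in $\{0,\dots,p-1\}$ is *reduced* if it is neither a repetition of a shorter word nor the one-letter word $(p-1)$. Put $[w]=\sum w_tp^t$. The irreducible representations over $\overline{\mathbf F}_p$ are the $\rho(w,\mu)$, where $w$ is a reduced word up to rotation and $\mu\in\overline{\mathbf F}_p^\times$. Here $\rho(w,\mu)$ is an unramified twist of $\operatorname{ind}(\omega_\ell^{[w]})$, normalized in §3.

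The problem raised in [Ber12] is to express the reduction in terms of the filtered $\varphi$-module. In dimension $2$, it has been solved in many ranges of weights and slopes. See [BLZ] and [BG], and for recent results [BGV], [GM] and [LTXZ]. For fixed $p$ and $k$, Rozensztajn [Roz] shows that the $a_p$ with a given reduction form a set described by finitely many discs. In higher dimension, one has Fontaine–Laffaille theory for weights in $[0,p-1]$, the algorithm of Caruso and Lubicz [CL] for one representation at a time, and the constraints of Bhatt, Gee and Kisin [BGK].

The explicit answers share a feature: a single formula serves for all $p$. For instance, if $p+3\leqslant k\leqslant 2p$, then $\overline V_{k,a_p}$ is reducible exactly when $\operatorname{val}(a_p)=1$, and its Frobenius eigenvalues are then the reductions of $((k-1)a_p/p)^{\pm1}$ (see [Ber11, §5.2]). The methods do not explain this, since they use objects whose size grows with $p$. Our main result is that the same uniformity holds in every dimension.

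Attach to $(p,\mathbf h,A)$ the point
$$\xi=(p,\ p^p,\ h_1,\dots,h_d,\ p^{h_1},\dots,p^{h_d},\ A)\in\overline{\mathbf Q}_p^{\,2+2d+d^2}.$$
A *condition* is a finite Boolean combination of inequalities $\operatorname{val}F(\xi)\leqslant \operatorname{val}F'(\xi)$, where $F$ and $F'$ are polynomials with integer coefficients. An *affine form* is a polynomial of degree at most $1$ with integer coefficients, and a *linear inequality* prescribes the sign of an affine form.

**Theorem A.** *Let $d,m\geqslant1$. There are an integer $p_0$ and a finite table, both computable from $d$ and $m$, with the following property. Each line of the table consists of*

- *a condition,*
- *words $w_1,\dots,w_r$ whose letters are affine forms in $(p,\mathbf h)$,*
- *monic polynomials $\Pi_1,\dots,\Pi_r$ whose coefficients are rational functions of $\xi$ over $\mathbf Q$.*

*If $p\geqslant p_0$, if $0\leqslant h_i<m(p-1)$ for all $i$, and if $A$ is admissible, then $\xi$ satisfies the condition of exactly one line. On that line, the coefficients of the $\Pi_j$ are defined and integral at $\xi$, and*
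$$\overline V_{\mathbf h,A}\simeq\bigoplus_{j=1}^r\ \bigoplus_{\overline\Pi_j(\mu)=0}\rho(w_j,\mu),$$
*the roots being counted with multiplicity. The table gives the restriction of $\overline V_{\mathbf h,A}$ to inertia for every odd $p$.*

Even for a single prime, this says that the loci on which the reduction has a given inertial type are semialgebraic over $\mathbf Q$, in all dimensions and weights. Across primes, it says that one finite computation settles the reduction problem for all weights below $m(p-1)$ and all large $p$.

Eliminating $A$ gives information about crystalline lifts.

**Theorem B.** *Let $d,m\geqslant 1$, and let $\mathbf h$ range over the weights with $0\leqslant h_i<m(p-1)$.*

1. *Fix lengths $\ell_1+\dots+\ell_r=d$. There is a computable Boolean combination of finitely many linear inequalities in $(p,\mathbf h,w_1,\dots,w_r)$ and finitely many congruences $F(p,\mathbf h)\equiv0 \bmod p^c$, with $F$ and $c$ independent of $p$, which has the following property. For every odd $p$ and all reduced words $w_j$ of length $\ell_j$, it holds if and only if some $\overline V_{\mathbf h,A}$ is isomorphic to $\bigoplus_j\rho(w_j,1)$ on inertia.*
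2. *There is a constant $c(d,m)$ with the following property. If $\overline V_{\mathbf h,A}$ can be defined over a finite field $k$, then $\overline V_{\mathbf h,A}\simeq\overline V_{\mathbf h,A'}$ for some $A'$ with entries in an extension of $W(k)[1/p]$ of degree at most $c(d,m)$.*

The choice $m=2d$ covers the Hodge–Tate weights of all Serre weights of $\operatorname{GL}_d$, up to twist. Part (1) thus concerns the lifting problem behind the conjectures of [GHS], including its non-generic cases. The closest earlier result of this kind is the construction by Le, Le Hung, Levin and Morra [LLLM] of local models over $\mathbf Z$, for generic tame types and weights which are small compared with $p$. The theorems are also analogous to the independence of $p$ proved in modular representation theory in [AJS].

Both rest on a structure theorem for Wach modules. After taking invariants under $\mathbf F_p^\times$, a Wach module is a module $M$ over $\mathcal O_E[\![u]\!]$, where $\varphi(u)=u(u+p)^{p-1}$ (see §1).

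**Theorem C.** *Suppose that $0\leqslant h_i<m(p-1)$ for all $i$, and let $M$ be attached to a lattice of $V_{\mathbf h,A}^*$. Then $M$ has a basis in which each entry of $\operatorname{Mat}(\varphi)^{-1}$ is an $\mathcal O_E$-linear combination of the functions*
$$u^b(u+p)^{a(p-1)-h_i},\qquad |a|\leqslant 3m,\quad |b|\leqslant3m,\quad 1\leqslant i\leqslant d. \tag{$*$}$$

The entries have degree comparable to $mp$, but their number of terms does not depend on $p$. We show that a bounded system of equations recognizes such matrices, and that a bounded computation finds their reduction.

The ring $\mathcal O_E[\![u]\!]$ comes from Fontaine [Fon] and Wach [Wa], and Wach used it to recover Fontaine–Laffaille theory, which is essentially the case $m=1$. The successive approximation in proposition 2.3 is of the kind used in [BLZ] and [Ber12]. The use of Newton polygons of twisted polynomials in §3 follows Le Borgne [LB].

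Theorem A has two limitations. The table is produced by elimination of quantifiers, so we do not obtain it in closed form. It also depends on $m$, so it is not a single formula for all weights at a fixed prime.

## 1. Wach modules over the cyclotomic $\mathbf Z_p$-extension

From now on, $H=m(p-1)$, we have $0\leqslant h_i<H$, and $A$ is admissible. Let $E$ be a finite extension of $\mathbf Q_p$ containing the entries of $A$, with ring of integers $\mathcal O$ and residue field $k_E$. We enlarge $E$ when needed.

The ring $\mathcal O[\![X]\!]$ has the usual Frobenius $\varphi(X)=(1+X)^p-1$ and the usual action of $\Gamma=\operatorname{Gal}(\mathbf Q_p(\mu_{p^\infty})/\mathbf Q_p)$. Let $\chi$ be the cyclotomic character and put $Q=\varphi(X)/X$. The following is the main result on Wach modules ([Ber04, III.4.2 and III.4.4]; see also [Ber12, §1]).

**Proposition 1.1.** *The $(\varphi,\Gamma)$-module of a lattice of $V_{\mathbf h,A}^*$ is generated by a free $\mathcal O[\![X]\!]$-module $N$ of rank $d$, stable under $\varphi$ and $\Gamma$, such that:*

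1. *$\Gamma$ acts trivially on $N/XN$;*
2. *$Q^{\max h_i}N\subset\mathcal O[\![X]\!]\cdot\varphi(N)$;*
3. *$E\otimes N/XN$, filtered by the images of $\operatorname{Fil}^jN=\{y:\varphi(y)\in Q^jN\}$, is isomorphic to $D_{\mathbf h,A}$.*

By Lubin–Tate theory there is a coordinate $Y=X+\cdots$ such that $\varphi(Y)=Y^p+pY$, on which the torsion subgroup $\Delta$ of $\Gamma$ acts through $\chi$. Put
$$u=Y^{p-1},\qquad q=u+p,\qquad z=\varphi(u)=uq^{p-1},\qquad S=\mathcal O[\![u]\!]=\mathcal O[\![q]\!].$$
Then $q$ is a unit multiple of $Q$. By (1), $N$ has a $\Delta$-invariant basis. Hence $M=N^\Delta$ is free of rank $d$ over $S$, and $q^HM\subset S\cdot\varphi(M)$.

We use the two completions
$$M_u=E[\![u]\!]\otimes_SM,\qquad M_q=E[\![q]\!]\otimes_SM.$$
Since $z$ is divisible by both $u$ and $q$, the Frobenius of $M$ extends continuously to two maps $\varphi:M_u\to M_u$ and $\varphi_q:M_u\to M_q$. Note that $M\cap q^jM_q=q^jM$ for $j\geqslant 0$, and likewise at $u$.

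Let $\gamma\in\Gamma$ satisfy $\chi(\gamma)=1+p$. It acts on $u^aM_u/u^{a+1}M_u$ by $\chi(\gamma)^{a(p-1)}$, so $M_u^{\gamma=1}$ maps bijectively to $M_u/uM_u=D_{\mathbf h,A}$. In this way we regard $\mathbf e$ as a basis of $M_u$, and we still have $\varphi(\mathbf e)=\mathbf eA$. Put $f_i=\varphi_q(e_i)$.

**Lemma 1.2.** *The vectors $q^{-h_i}f_i$ form a basis of $M_q$.*

*Proof.* Write $D=D_{\mathbf h,A}$. The $f_i$ form a $\gamma$-invariant basis of $M_q[1/q]$. If $c=\gamma(Y)/Y$, then $\gamma(q)/q=\varphi(c)/c$, whose value at $q=0$ is $\chi(\gamma)$. As $\chi(\gamma)$ is not a root of unity, $E[\![q]\!]$ has a uniformizer $\tau$ with $\gamma(\tau)=\chi(\gamma)\tau$.

The lattice $M_q$ is stable under $\gamma$, so it is the product of its intersections with the eigenspaces $\tau^{-j}\varphi_q(D)$. Therefore
$$M_q=\sum_jq^{-j}E[\![q]\!]\cdot\varphi_q(F^j)$$
for some decreasing filtration $F^\bullet$ of $D$.

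Let $y=\sum_a u^ay_a\in M_u$, with $y_a\in D$. In a basis adapted to $F^\bullet$, we see that $\varphi_q(y)\in q^jM_q$ if and only if $y_a\in F^{j-a(p-1)}$ for all $a$. Since $M[1/p]$ is dense in $M_u$, the image of $(M\cap\operatorname{Fil}^jN)[1/p]$ in $D$ is $F^j$. By averaging over $\Delta$, this is also the image of $\operatorname{Fil}^jN[1/p]$. Hence $F^j=\operatorname{Fil}^jD$. ∎

Let $K_\infty$ be the cyclotomic $\mathbf Z_p$-extension of $\mathbf Q_p$, and let $\mathcal A$ be the $p$-adic completion of $S[1/u]$. By [Fon, A.1 and A.3], étale $\varphi$-modules over $\mathcal A$ are equivalent to $\mathcal O$-representations of $\operatorname{Gal}(\overline{\mathbf Q}_p/K_\infty)$, and $\mathcal A\otimes M$ corresponds to the chosen lattice.

The extension $K_\infty/\mathbf Q_p$ is totally wildly ramified, so the two Galois groups have the same tame quotient and the same semisimple mod $p$ representations. If $\mathcal M$ is an étale $\varphi$-module over $k_E(\!(u)\!)$, we write $\operatorname{rep}(\mathcal M)$ for the dual of the semisimple representation of $\operatorname{Gal}(\overline{\mathbf Q}_p/\mathbf Q_p)$ obtained in this way. By the Brauer–Nesbitt theorem, $\overline V_{\mathbf h,A}$ is $\operatorname{rep}$ of the reduction of *any* étale $\varphi$-stable $\mathcal A$-lattice in $\mathcal A[1/p]\otimes M$.

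## 2. Frobenius matrices with few terms

This section contains the proof of theorem C and of a converse to it. We write $q^{\mathbf h}=\operatorname{diag}(q^{h_1},\dots,q^{h_d})$.

**Definition.** A *model* of $(\mathbf h,A)$ is a pair $(B,G)$ of $d\times d$ matrices. The entries of $B$ are $\mathcal O$-linear combinations of the functions $(*)$. The entries of $G$ are polynomials in $E[u]$ of degree less than $m$, with $\det G(0)\neq0$. We require that

1. $A\,\varphi(G)\,B-G\in u^m\operatorname{M}_d(E[\![u]\!])$;
2. $q^{\mathbf h}\,\varphi(G)\,B$ has no pole at $q=0$.

The divided Frobenius maps $q^{-j}\varphi$ need not generate $M$. The key lemma says that what they miss is killed by $u^m$, an exponent which does not involve $p$.

**Lemma 2.1.** *If $x\in M$, there are $y_0,\dots,y_{p-1}\in M$ such that*
$$u^mx=\sum_{t=0}^{p-1}q^{t-H}\varphi(y_t)$$
*and such that each term of the sum belongs to $M$.*

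*Proof.* The ring $S$ is free over $\varphi(S)=\mathcal O[\![z]\!]$, with basis $1,q,\dots,q^{p-1}$. As $q^Hx$ belongs to $S\cdot\varphi(M)\simeq S\otimes_{\varphi,S}M$, we can write
$$u^mq^Hx=\sum_tq^t\varphi(y_t)\quad\text{with }y_t\in M.$$
We must show that each $q^t\varphi(y_t)$ lies in $q^HM$.

Let $R$ be the $z$-adic completion of $S[1/p]$, so that
$$R=\bigoplus_{t=0}^{p-1}q^tE[\![z]\!]=E[\![u]\!]\times E[\![q]\!].$$
Write $y_t=\sum_iy_{t,i}(u)e_i$ in $M_u$. The coordinates of $u^mq^Hx$ in the basis $1\otimes e_i$ of $R\otimes_{\varphi}M_u$ are the elements
$$c_i=\sum_tq^ty_{t,i}(z).$$
They are divisible by $u^m$. By lemma 1.2, the image of $c_i$ in $E[\![q]\!]$ is divisible by $q^{H-h_i}$. Hence $c_i\in u^mq^{H-h_i}R$.

Write $H-h_i=a(p-1)+b$, with $0\leqslant a\leqslant m$ and $0\leqslant b\leqslant p-2$. Then
$$u^mq^{H-h_i}R\subset z^aq^bR\subset q^{H-h_i}R.$$
Moreover
$$q^bR=\bigoplus_{t<b}q^tzE[\![z]\!]\ \oplus\ \bigoplus_{t\geqslant b}q^tE[\![z]\!],$$
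because the right side is contained in the left side and both have codimension $b$ in $R$. The ideal $z^aq^bR$ is therefore compatible with the direct sum decomposition of $R$.

It follows that each $q^ty_{t,i}(z)$ lies in $z^aq^bR$, and so in $q^{H-h_i}R$. By lemma 1.2, $q^t\varphi(y_t)$ belongs to $M\cap q^HM_q=q^HM$. ∎

**Proposition 2.2.** *Let $\mathbf n$ be a basis of $M$. There is a model $(B,G)$ such that $\mathbf n\equiv\mathbf eG\bmod u^m$ and $\varphi(\mathbf n)B\in\mathbf n+u^mM^d$.*

*Proof.* Apply lemma 2.1 to a vector $x$ of $\mathbf n$. We modify each term $q^{t-H}\varphi(y_t)$ twice, each time by an element of $u^{2m}M$.

First, truncate the coordinates of $y_t$ in the basis $\mathbf n$ to polynomials of degree less than $2m$. This is allowed because $q^{t-H}z^{2m}\in u^{2m}S$. Discard the terms which become zero.

Next, let $j$ be the least integer $\geqslant H-t$ which is congruent modulo $p-1$ to one of the $h_i$. Then $j=h_i+a(p-1)$ for some $i$, with $|a|\leqslant m$. By lemma 1.2, the exact power of $q$ dividing $\varphi(y_t)$ in $M$ is congruent modulo $p-1$ to one of the weights. It is at least $H-t$, hence at least $j$. In the product
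$$q^{t-H}\varphi(y_t)=q^{j+t-H}\cdot q^{-j}\varphi(y_t),$$
the second factor thus lies in $M$. We replace the first factor by its truncation modulo $u^{2m}$.

Divide the modified sum by $u^m$. We obtain an element of $x+u^mM$ whose coordinates in $\varphi(\mathbf n)$ are $\mathcal O$-linear combinations of functions
$$u^{s-m}z^{s'}q^{-h_i-a(p-1)},\qquad 0\leqslant s,s'<2m,\quad |a|\leqslant m.$$
These are among the functions $(*)$. Doing this for each $x$ gives the matrix $B$.

Write $\mathbf n=\mathbf e\widehat G$ with $\widehat G\in\operatorname{GL}_d(E[\![u]\!])$. In $M_u$, the congruence $\varphi(\mathbf n)B\equiv\mathbf n$ reads $A\varphi(\widehat G)B\equiv\widehat G\bmod u^m$. In $M_q$, lemma 1.2 shows that $q^{\mathbf h}\widehat G(z)B$ has no pole. In particular, $B$ has no pole at $u=0$ and $q^HB$ has none at $q=0$. Since $z^m=u^mq^H$, both statements remain true when $\widehat G$ is replaced by its truncation $G$ modulo $u^m$. ∎

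**Proposition 2.3.** *Let $(B,G)$ be any model. Then $B\in\operatorname{GL}_d(S[1/q])$, and there are linearly independent vectors $\mathbf x=(x_1,\dots,x_d)$ in $M[1/p]$ such that $\mathbf x=\varphi(\mathbf x)B$. Consequently $\overline V_{\mathbf h,A}$ is $\operatorname{rep}$ of the $\varphi$-module with matrix $\overline B^{-1}$.*

*Proof.* The entries of $B$ lie in $\mathcal O[u,1/u,1/q]$. The matrix $\varphi(G)$ takes the invertible value $G(0)$ both at $u=0$ and at $q=0$. Conditions (1) and (2) therefore show that
$$q^{H-1}B\qquad\text{and}\qquad\delta=q^{h_1+\dots+h_d}\det B$$
have no poles. As $u$ and $q$ are monic, they are polynomials with coefficients in $\mathcal O$. By (1), $\delta(0)=p^{h_1+\dots+h_d}/\det A$, which is a unit because $A$ is admissible. Thus $\delta\in S^\times$, which proves the first assertion.

Put $\Phi(\mathbf x)=\varphi(\mathbf x)B$. Choose $\mathbf x_0\in M[1/p]^d$ with $\mathbf x_0=\mathbf eG+u^m\mathbf v$, where $\mathbf v\in M_u^d$. At $q=0$ we have
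$$\Phi(\mathbf x_0)=\mathbf f\,\varphi(G)B+z^m\varphi_q(\mathbf v)B,$$
which lies in $M_q^d$ by (2) and lemma 1.2. Hence $\Phi(\mathbf x_0)\in M[1/p]^d$. By (1), the vector $\mathbf y=\Phi(\mathbf x_0)-\mathbf x_0$ then lies in $u^mM[1/p]^d$.

Let $\mathfrak m$ be the maximal ideal of $S$. The identity
$$\Phi(u^m\mathbf v')=u^m\,q\,\varphi(\mathbf v')\,(q^{H-1}B)$$
shows that $\Phi$ maps $u^m\mathfrak m^nM^d$ into $u^m\mathfrak m^{n+1}M^d$. The series $\mathbf x=\mathbf x_0+\sum_{n\geqslant0}\Phi^n(\mathbf y)$ therefore converges to a fixed point of $\Phi$. Its entries are linearly independent, because $\mathbf x\equiv\mathbf eG(0)\bmod u$.

The $\mathcal A$-span of $\mathbf x$ is an étale lattice in $\mathcal A[1/p]\otimes M$ on which $\varphi$ has matrix $B^{-1}$. The last assertion follows from the end of §1. ∎

*Proof of theorem C.* Take the model of proposition 2.2, and take $\mathbf x_0=\mathbf n$ in the preceding proof. Then $\mathbf y\in u^mM^d$, so $\mathbf x\in\mathbf n+u^mM^d$. Hence $\mathbf x$ is a basis of $M$, and in it $\operatorname{Mat}(\varphi)^{-1}=B$. ∎

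## 3. Semisimplifying $\varphi$-modules

Let $\mathcal R=k_E(\!(u)\!)[\varphi]$ be the twisted polynomial ring, in which $\varphi\cdot c(u)=c(u^p)\cdot\varphi$. It is a domain, and its left ideals are principal. The Frobenius is $k_E$-linear, so that no $p$-th powers of coefficients will appear below.

The classification of irreducible mod $p$ representations says that, for $k_E$ large enough, the constituents of an étale $\varphi$-module have the form $\mathcal R/\mathcal R(\varphi^\ell-\mu u^{[w]})$, with $w$ reduced of length $\ell$. We define $\rho(w,\mu)$ to be $\operatorname{rep}$ of this module.

The *class* of $s\in\mathbf Q$ is the orbit of its image in $\mathbf Q/\mathbf Z[1/p]$ under multiplication by $p$. The map $w\mapsto[w]/(p^\ell-1)$ identifies reduced words of length $\ell$, up to rotation, with classes of cardinality $\ell$.

Let $L=\sum c_j\varphi^j$ be a nonzero element of $\mathcal R$, and let $c_j^0u^{v_j}$ be the term of lowest degree of $c_j$. For $s\in\mathbf Q$, put
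$$\nu_L(s)=\min_j\,(v_j+p^js),\qquad I_{L,s}(T)=\sum_{v_j+p^js=\nu_L(s)}c_j^0\,T^j.$$
We consider $I_{L,s}$ up to multiplication by monomials, and normalize it to be monic with nonzero constant term. It is equal to $1$ for all but finitely many $s$, and $\sum_s\deg I_{L,s}\leqslant\deg L$.

If two indices $j$ and $j'$ occur in $I_{L,s}$, then $(p^j-p^{j'})s\in\mathbf Z$. So if $s$ lies in the class of a word $w$ of length $\ell$, then $I_{L,s}$ is a polynomial in $T^\ell$. We define $\Pi_{L,w}$ by
$$\Pi_{L,w}(T^\ell)=\prod_{s\text{ in the class of }w}I_{L,s}(T).$$

**Lemma 3.1.** *If $\mathcal R/\mathcal RL$ is étale, then the multiplicity of $\rho(w,\mu)$ in $\operatorname{rep}(\mathcal R/\mathcal RL)$ is the multiplicity of $\mu$ as a root of $\Pi_{L,w}$.*

*Proof.* Let $\mathcal R$ act on Puiseux series with coefficients in $k_E[T]$, with $\varphi$ acting by $g(u)\mapsto Tg(u^p)$. Before normalization, the lowest term of $L(u^s)$ is $I_{L,s}(T)u^{\nu_L(s)}$. Since the functions $\nu$ are strictly increasing, we get
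$$I_{L_1L_2,s}=I_{L_1,\nu_{L_2}(s)}\cdot I_{L_2,s}.$$
The map $\nu_{L_2}$ is a bijection of $\mathbf Q$ which preserves each class. Hence $\Pi_{L_1L_2,w}=\Pi_{L_1,w}\Pi_{L_2,w}$.

A composition series of $\mathcal R/\mathcal RL$ comes from a factorization of $L$. We may therefore assume that $\mathcal R/\mathcal RL\simeq\mathcal R/\mathcal RL_0$, where $L_0=\varphi^\ell-\mu u^{[w]}$. The image of $1$ is represented by some $C\ne 0$ of degree less than $\ell$, and $LC=C'L_0$ with $\deg C'=\deg C$.

For degree reasons, $\Pi_{C,w}=\Pi_{C',w}=1$. Hence $\Pi_{L,w}=\Pi_{L_0,w}=T-\mu$. Since $\deg L=\ell$, the other classes contribute nothing. ∎

By a *case distinction*, we mean a partition of the set of $(p,\mathbf h)$ according to finitely many linear inequalities.

**Lemma 3.2.** *Let $n(p,\mathbf h)$ be an integer polynomial of degree at most $1$ in $\mathbf h$, and let $\ell\geqslant1$. There is a case distinction such that, in each case, the sign of $n$ is constant and the base $p$ digits of the remainder of $n$ modulo $p^\ell-1$ are affine forms.*

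*Proof.* Write $n=\sum_{j=0}^rp^jL_j$, where the $L_j$ are affine forms. Since $0\leqslant h_i\leqslant mp$, there is a constant $C$ with $|L_j|\leqslant Cp$. If $|L_r|>rC$, then $n$ has the sign of $L_r$. Otherwise $L_r$ takes one of finitely many values $c$. If $r\geqslant 1$, we then drop $L_r$ and add $cp$ to $L_{r-1}$. The assertion on the sign follows by induction on $r$.

Modulo $p^\ell-1$, we may assume that $r=\ell-1$. Then $n=O(p^\ell)$, so the quotient of $n$ by $p^\ell-1$ is bounded. By the first part, we may assume that this quotient is constant, and subtract the corresponding multiple of $p^\ell-1$.

The quotient $c$ of $L_0$ by $p$ is also bounded, and is determined by linear inequalities. The lowest digit is $L_0-cp$. We carry $c$ into $L_1$ and continue. ∎

Let $\beta$ be the family of coefficients of $B$ with respect to the functions $(*)$. The number of these coefficients depends only on $d$ and $m$. Each entry of $\overline B$ has the form $\sum\overline\beta_{a,b,i}\,u^{b+a(p-1)-h_i}$.

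A *shape* is a finite list of words $w_j$ whose letters are affine forms in $(p,\mathbf h)$, together with a positive integer $d_j$ for each word. Given $(p,\mathbf h)$, we say that a semisimple representation *has this shape, with polynomials $\Pi_j$*, if:

- the words $w_j$ are reduced, and pairwise distinct up to rotation;
- each $\Pi_j\in\overline{\mathbf F}_p[T]$ is monic of degree $d_j$;
- the representation is $\bigoplus_j\bigoplus_{\Pi_j(\mu)=0}\rho(w_j,\mu)$.

The $\Pi_j$ are then determined by the representation and the shape.

**Proposition 3.3.** *The triples $(p,\mathbf h,\overline\beta)$ with $\det\overline B\neq0$ fall into finitely many cases. Each case is defined by linear inequalities in $(p,\mathbf h)$ and by the vanishing or nonvanishing of integer polynomials in $\overline\beta$. In each case, the representation attached to the matrix $\overline B^{-1}$ has a fixed shape, and the coefficients of its polynomials are fixed quotients of integer polynomials in $\overline\beta$. These data are computable from $d$ and $m$.*

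*Proof.* Let $x_1,\dots,x_d$ be the given basis of the module. Let $\mathcal M_i$ be the $\varphi$-submodule generated by $x_1,\dots,x_i$. Then $\mathcal M_i/\mathcal M_{i-1}=\mathcal R/\mathcal RL_i$, with $L_i$ monic of some degree $r_i$.

Consider the matrix whose columns are the $\varphi^j(x_i)$ for $0\leqslant j\leqslant d$. The $r_i$ are determined by which of its minors vanish. The $\varphi^j(x_i)$ with $j<r_i$ form a basis, so by Cramer's rule the coefficients of the $L_i$ are quotients of minors.

Each minor is itself a quotient of universal integer polynomials in the entries of $\overline B,\varphi(\overline B),\dots,\varphi^{d-1}(\overline B)$. Such a polynomial expands as
$$\sum_nC_n(\overline\beta)\,u^{n(p,\mathbf h)}.$$
Here $n$ runs over a fixed finite set of integer polynomials of degree at most $1$ in $\mathbf h$, and the $C_n$ are fixed integer polynomials.

By lemma 3.2, after a case distinction we know how the exponents are ordered, equalities included. We collect equal powers of $u$, and distinguish cases according to which coefficients vanish. In each case, the $r_i$ are constant. For each $L_i$, the $v_j$ are fixed polynomials of degree at most $1$ in $\mathbf h$, and the $c_j^0$ are fixed quotients of integer polynomials in $\overline\beta$.

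The $s$ with $I_{L_i,s}\ne1$ have the form $(v_j-v_{j'})/(p^{j'}-p^j)$ with $j<j'$. Which indices attain $\nu_{L_i}(s)$ is decided by the signs of polynomials as in lemma 3.2. The class of $s$ is read from the digits of $v_j-v_{j'}$ modulo $p^{j'-j}-1$, which are affine forms after a further case distinction.

Whether a word is periodic, and whether two words agree up to rotation, are decided by equalities between affine forms. We now group the $I_{L_i,s}$ by class and apply lemma 3.1. ∎

## 4. Independence of $p$ for the reduction

In this section, a *field* is an algebraically closed field of characteristic $0$ with a nontrivial valuation. A *formula* is a first-order formula without parameters in the language of valued fields. Variables in the residue field are allowed, since they can be replaced by integral lifts.

We use two facts from model theory.

- **Elimination of quantifiers** (Robinson [Rob]; see [PD, §4.4]). Every formula is equivalent, in all fields at once, to a condition, and this condition can be computed. In particular, the truth of a formula at a point does not change when the field is extended.
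- **Compactness.** Suppose that a formula implies the disjunction of a countable family of formulas in all fields. Then it implies a finite subdisjunction. If the implication is known only in residue characteristic $0$, then a finite subdisjunction is implied in residue characteristic $0$ and in all sufficiently large residue characteristics.

**Proposition 4.1.** *There are a finite set of shapes $\sigma$ and formulas $\theta_\sigma(\xi,\Pi)$, computable from $d$ and $m$, with the following properties. Let $\xi$ be attached to $(p,\mathbf h,A)$.*

1. *If $A$ is admissible, then $\theta_\sigma(\xi,\Pi)$ holds for some $\sigma$ and some family $\Pi$ of polynomials over $\overline{\mathbf F}_p$.*
2. *If $\theta_\sigma(\xi,\Pi)$ holds, then $A$ is admissible and $\overline V_{\mathbf h,A}$ has shape $\sigma$ with polynomials $\Pi$.*

*Proof.* An affine form in $(p,\mathbf h)$ is the valuation of a Laurent monomial in $p$, $p^p$ and the $p^{h_i}$. Linear inequalities are therefore conditions on $\xi$. Weak admissibility is a formula too: we quantify over bases of $\varphi$-stable subspaces, and compare the valuation of a determinant with a sum of weights.

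Next we check that being a model is a formula in $\xi$, $\beta$ and the coefficients of $G$. The entries of $\varphi(G)B$ are combinations of a fixed finite set of functions $u^bq^n$, where $b\geqslant-3m$ is a fixed integer and $n$ is an affine form.

For condition (1), substitute
$$q^n\equiv p^n\sum_{t<4m}\binom nt\Big(\frac up\Big)^t\mod u^{4m}.$$
Each $\binom nt$ is a fixed polynomial in $(p,\mathbf h)$ over $\mathbf Q$, and $p^n$ is a Laurent monomial in $\xi$. After clearing denominators, (1) becomes a fixed finite system of polynomial equations.

For condition (2), multiply by $u^{3m}$, which is a unit at $q=0$, and substitute $u=q-p$. Each entry becomes a finite sum $\sum_nC_nq^n$, where the $n$ are affine forms and the $C_n$ are fixed integer polynomials in $p$, $\beta$ and $G$. The entry has no pole if and only if, for each $n$ taking a negative value, the sum of the $C_{n'}$ over all $n'$ taking that same value is zero. This is a formula.

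Let $\theta_\sigma(\xi,\Pi)$ say that $A$ is admissible, and that there is a model for which $(p,\mathbf h,\overline\beta)$ falls in a case of proposition 3.3 giving the shape $\sigma$ and the polynomials $\Pi$. Assertion (1) follows from propositions 2.2 and 2.3. A solution in $\overline{\mathbf Q}_p$ is defined over some finite extension $E$, so assertion (2) follows from proposition 2.3. ∎

*Proof of theorem A.* For each $\sigma$, let $Z_\sigma$ be the set of points $\xi$, in an arbitrary field, such that the first coordinate of $\xi$ is nonzero of positive valuation and exactly one $\Pi$ satisfies $\theta_\sigma(\xi,\Pi)$. By elimination of quantifiers, $Z_\sigma$ is defined by a condition.

The polynomials of a representation of a given shape are unique. By proposition 4.1, the point attached to an admissible $(p,\mathbf h,A)$ therefore lies in some $Z_\sigma$, and $\overline V_{\mathbf h,A}$ then has shape $\sigma$. This gives the restriction to inertia for every odd $p$.

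It remains to express $\Pi$ by rational functions. Let $\xi\in Z_\sigma$ be a point in a field of residue characteristic $0$, and let $k_0$ be the residue field of $\mathbf Q(\xi)$. The valuation on $\mathbf Q(\xi)$ is nontrivial, so $\xi$ also belongs to $Z_\sigma$ in the algebraic closure of $\mathbf Q(\xi)$. Hence $\Pi$ has coefficients in $\overline k_0$.

By uniqueness, $\Pi$ is fixed by the decomposition group, which maps onto $\operatorname{Gal}(\overline k_0/k_0)$. So $\Pi$ has coefficients in $k_0$. In other words, there is a family of rational functions over $\mathbf Q$, defined and integral at $\xi$, whose values reduce to the coefficients of $\Pi$.

There are countably many families of rational functions, and for each of them this property of $\xi$ is a formula. By compactness, finitely many families suffice for all points of $Z_\sigma$, in residue characteristic $0$ or at least $p_0$. We can find these families and $p_0$ by enumeration, because elimination of quantifiers turns the statement that a given finite list suffices into a condition on the valuations of finitely many integers.

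Subdivide $Z_\sigma$ according to which family applies. The remaining part of $Z_\sigma$ is empty for $p\geqslant p_0$, and we give it arbitrary monic polynomials of the right degrees. Finally, make the resulting sets disjoint and eliminate quantifiers. This gives the lines of the table. ∎

## 5. Independence of $p$ for crystalline lifts

Write $\xi=(\eta,A)$, so that $\eta=(p,p^p,\mathbf h,p^{h_1},\dots,p^{h_d})$. To prove theorem B, we remove the exponentials from conditions on $\eta$.

**Lemma 5.1.** *Every condition on $\eta$ is equivalent, for $0\leqslant h_i<m(p-1)$, to a finite Boolean combination of linear inequalities in $(p,\mathbf h)$ and congruences $F(p,\mathbf h)\equiv0\bmod p^c$.*

*Proof.* An integer polynomial in $\eta$ is a finite sum $\sum_\alpha F_\alpha(p,\mathbf h)\,p^{L_\alpha}$, where the $F_\alpha$ are integer polynomials and the $L_\alpha$ are affine forms. It suffices to show that, after splitting into cases of the stated kind, its valuation is an affine form or $+\infty$. We argue by induction on the number of terms.

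There is a constant $C$ such that $|F_\alpha(p,\mathbf h)|\leqslant p^C$. So $\operatorname{val}F_\alpha(p,\mathbf h)$ belongs to $\{0,\dots,C,+\infty\}$, and is determined by congruences modulo $p,\dots,p^{C+1}$. We may assume that these valuations are constant and that a given $L_\alpha$ is the smallest of the forms. There are three possibilities.

- If $F_\alpha(p,\mathbf h)=0$, we drop this term.
- If it is nonzero and $L_{\alpha'}-L_\alpha>C$ for all $\alpha'\neq\alpha$, the valuation of the sum is $L_\alpha+\operatorname{val}F_\alpha(p,\mathbf h)$.
- Otherwise, $L_{\alpha'}-L_\alpha=c$ for some $\alpha'\ne\alpha$ and some $c\in\{0,\dots,C\}$. We merge the two terms into $(F_\alpha+p^cF_{\alpha'})p^{L_\alpha}$.

In the first and third cases the number of terms has decreased. ∎

*Proof of theorem B.* (1) By proposition 4.1, the required $A$ exists if and only if there is a shape $\sigma$ such that:

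- there are $A$ and $\Pi$ satisfying $\theta_\sigma((\eta,A),\Pi)$;
- the words of $\sigma$, each repeated $d_j$ times, are $w_1,\dots,w_r$ up to order and rotation.

The first statement is a condition on $\eta$, to which lemma 5.1 applies. The second is a Boolean combination of equalities between affine forms.

(2) Choose $\sigma$ and $\Pi$ with $\theta_\sigma(\xi,\Pi)$. An element $g$ of $\operatorname{Gal}(\overline{\mathbf F}_p/k)$ sends $\rho(w,\mu)$ to $\rho(w,g\mu)$, so $\Pi$ has coefficients in $k$. Lift them to a tuple $\pi$ of elements of $W(k)$.

Consider the formula $\theta_\sigma((\eta,A'),\overline\pi)$ in the unknown $A'$. Let $(\eta,\pi)$ be any point, in any field, such that the first coordinate of $\eta$ is nonzero of positive valuation. If the formula has a solution, then it has one in the algebraic closure of $\mathbf Q(\eta,\pi)$. Each entry of that solution is a root of a nonzero polynomial whose coefficients are integer polynomials in $(\eta,\pi)$.

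By compactness, finitely many choices of these polynomials suffice for all such points in all fields. There is therefore a solution whose degree over $\mathbf Q(\eta,\pi)$ is bounded in terms of $d$ and $m$. We apply this to our point, whose coordinates lie in $W(k)$, and conclude by proposition 4.1. ∎

**Corollary 5.2.** *In the situation of theorem B (1):*

1. *There is a nonzero integer polynomial $P$, independent of $p$, such that for $p\nmid P(\mathbf h)$ the existence of a lift is decided by linear inequalities alone.*
2. *If the $h_i$ and the letters of the $w_j$ are fixed affine forms in $p$, then a lift exists either for all large $p$ or for no large $p$.*

*Proof.* For (1), expand each nonzero polynomial occurring in a congruence as $F=p^jF_j(\mathbf h)+p^{j+1}F_{j+1}(\mathbf h)+\cdots$ with $F_j\neq0$. Let $P$ be the product of these $F_j$. If $p\nmid P(\mathbf h)$, then each $F(p,\mathbf h)$ has valuation $j$.

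For (2), the sign and the valuation at $p$ of a fixed integer polynomial in $p$ are constant for large $p$. ∎

## 6. Unramified base fields

Let $K$ be the unramified extension of $\mathbf Q_p$ of degree $f$, and assume that $E\supset K$. The filtered $\varphi$-module of a $d$-dimensional crystalline representation of $\operatorname{Gal}(\overline{\mathbf Q}_p/K)$ is an $E$-vector space of dimension $df$. It is graded by $\mathbf Z/f\mathbf Z$, and $\varphi$ has degree $1$. In a homogeneous basis it is some $D_{\mathbf h,A}$, with $df$ weights and a block cyclic matrix $A$.

The irreducible mod $p$ representations correspond to the equations $\varphi^{f\ell}x=\mu u^{[w]}x$, with $x$ of degree $0$. Here $w$ has length $f\ell$, and its periods and rotations are taken in multiples of $f$.

**Theorem 6.1.** *With these conventions, theorems A, B and C hold over $K$, with tables and constants depending only on $d$, $f$ and $m$.*

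*Proof.* Proposition 1.1 is proved in [Ber04] over every unramified field. The Wach module is a graded $\mathcal O[\![X]\!]$-module of rank $df$, to which lemma 1.2 applies unchanged.

In the definition of a model, require $G$ to be block diagonal and $B$ to have the block pattern of $A^{-1}$. In lemma 2.1, the $y_t$ are homogeneous if $x$ is. So proposition 2.2, applied to a homogeneous basis, produces such a model. In proposition 2.3, choose $\mathbf x_0$ homogeneous. Then $\mathbf x$ is homogeneous, and spans a graded étale lattice.

The reduction is attached to the operator $\varphi^f$ on the part of degree $0$. Lemma 3.1 holds for this operator, with $p$ replaced by $p^f$. The inverse of its matrix is a block of $\varphi^{f-1}(\overline B)\cdots\varphi(\overline B)\overline B$. Its entries are again bounded sums of monomials whose exponents have degree at most $1$ in $\mathbf h$, so the proof of proposition 3.3 applies.

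Finally, weak admissibility is tested on graded subspaces and is still a formula. The arguments of §§4–5 need no other change. ∎
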